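\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\KU}{\mathrm{K}}
\newcommand{\Riem}{\mathcal{R}}
\newcommand{\Stolz}[1]{\mathrm{R}^{\mathrm{spin}}_{#1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Lens}{\mathrm{L}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\St}{St}
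\DeclareMathOperator{\inddiff}{inddiff}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\MI}{MI}
\DeclareMathOperator{\Var}{Var}

\title{Positive scalar curvature and the kernel of the index difference}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d\geq 7$.
We show that the index difference from the space of positive scalar curvature metrics on $S^d$ to real K-theory fails to be injective on infinitely many homotopy groups, at every prime.
The same follows for every closed simply connected spin $d$-manifold that admits such a metric.
On the sphere, the new classes already vanish in the relative group of Stolz' positive scalar curvature sequence, so concordance does not imply isotopy for families.
The main ingredient is a deformation of metrics which localizes the index of a family on a set whose local complexity is bounded in terms of $d$ alone.
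We combine it with the work of Lannes and Zarati on the Segal conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed simply connected spin manifold of dimension $d$.
Let $\Riem^+(M)$ be its space of metrics of positive scalar curvature (psc), and fix $g_0\in\Riem^+(M)$.
Index theory gives access to this space through two homomorphisms:
\begin{equation}\label{eq:maps}
\pi_k(\Riem^+(M),g_0)\xrightarrow{\ \St\ }\Stolz{k+d+1}\xrightarrow{\ \alpha\ }\KO_{k+d+1}.
\end{equation}

The middle term is \emph{Stolz' relative group} of a point.
Its elements are represented by compact spin manifolds together with a psc metric on the boundary, and $\alpha$ is the \emph{relative index map}.
Two psc metrics on a closed spin manifold $Y$ have a \emph{difference class}, represented by $Y\times[0,1]$.
A family of psc metrics on $M$ over $S^k$ yields a psc metric on $S^k\times M$ once the base is made large.
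The map $\St$ takes the difference class of this metric and the one obtained from the constant family.
By Stolz' classification theorem, see~\cite[Section~5]{RS}, it records exactly the concordance class of the family if $d\geq5$.
The composition~\eqref{eq:maps} is induced by Hitchin's \emph{index difference}
\[
\inddiff\colon\Riem^+(M)\to\Omega^{\infty+d+1}\KO .
\]

Much is known about the images of these maps.
After work of Hitchin~\cite{Hit}, Gromov and Lawson~\cite{GL}, and Hanke, Schick and Steimle~\cite{HSS}, it was shown by Botvinnik, Ebert and Randal-Williams~\cite[Theorem~A]{BERW} that~\eqref{eq:maps} is rationally surjective for all $k$ if $d\geq6$.
In the presence of a fundamental group, lower bounds for the image of $\alpha$ are due to Botvinnik and Gilkey~\cite{BG}, B\'arcenas and Zeidler~\cite{BZ}, and Xie, Yu and Zeidler~\cite{XYZ}.
Such bounds would amount to a classification if the index were a complete invariant.

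This leads to the question of the kernel.
Ruberman~\cite{Rub} found concordant psc metrics on $4$-manifolds which are not isotopic.
Hertl~\cite{Her} gave a counterexample to the conjecture that $\Riem^+(M)$ is always equivalent to the corresponding space of concordances.
Frenck and Hertl~\cite{FH} recently detected homotopy classes without Dirac operators, by means of the homology of the fundamental group.
For simply connected spin manifolds of dimension at least five, however, no element in the kernel of~\eqref{eq:maps} appears to have been known.
It thus remained possible that $\inddiff$ is a weak homotopy equivalence.
Our main result rules this out.

\begin{thm}\label{thm:main}
Let $d\geq7$, let $p$ be a prime, and let $g_\circ$ be the round metric on $S^d$.
There are infinitely many $k$ with $k+d\equiv2\bmod4$ such that
\[
\ker\Bigl(\St\colon\pi_k(\Riem^+(S^d),g_\circ)\to\Stolz{k+d+1}\Bigr)\otimes\Z_{(p)}\neq0 .
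\]
\end{thm}

\begin{rem}
The proof is by contradiction and does not identify the degrees $k$.
It does not decide whether the classes have finite order.
It also says nothing about the injectivity of $\alpha$.
\end{rem}

\begin{cor}\label{cor:inddiff}
Let $M$ be a closed simply connected spin manifold of dimension $d\geq7$ which admits a psc metric.
Then for some $g_0\in\Riem^+(M)$ and every prime $p$, the index difference on $\pi_k(\Riem^+(M),g_0)\otimes\Z_{(p)}$ has a non-trivial kernel for infinitely many $k$.
In particular, $\inddiff$ is not a weak homotopy equivalence.
\end{cor}

\begin{cor}\label{cor:conc}
Let $d\geq7$.
For infinitely many $k$, there is a family of psc metrics on $S^d$ over $S^k$ which is concordant to the constant family but not null-homotopic.
That is, the comparison map from $\Riem^+(S^d)$ to the concordance space of~\textup{\cite{FH,Her}} is not injective on $\pi_k$.
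\end{cor}

The idea is that a fixed dimension limits the complexity of an index.
We consider families of metrics on a $d$-manifold, with control maps to $\R^N$, which have psc over the boundary of the parameter space.
Theorem~\ref{thm:bounded} says that the index of such a family factors through a spectrum built from a bounded number of suspension spectra.
The bound depends only on $d$.
For large $N$, a form of the Segal conjecture then forces the index to vanish over $\mathrm{B}\Z/p$.
On the other hand, if Theorem~\ref{thm:main} failed, obstruction theory would produce a controlled family with non-zero index.

Several ingredients have predecessors.
Enlarging a metric along graphs of prescribed mean curvature goes back to Schoen and Yau~\cite{SY}.
Doing this repeatedly in order to flatten a map is the method of OpenAI~\cite{OAI}.
Ma, Wang, Xie, Yu and Zhu~\cite{MWXYZ} combined that method with family index theory.
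We need a different estimate, with a logarithmic loss, and prove it from scratch in Section~\ref{sec:stretch}.
It is modelled on Perelman's entropy formula~\cite{Per}, with the Fisher metric in the role of the Ricci tensor; compare Chow and Koirala~\cite{CK}.
Lemma~\ref{lem:packing} is in the spirit of Miclo's work on hyperboundedness~\cite{Mic}.
Section~\ref{sec:deloop} is a finite version of Segal's delooping machine~\cite{Seg}.
An infinite loop structure on the round component of $\Riem^+(S^d)$ was first obtained by Ebert and Randal-Williams~\cite{ERW}.

Throughout, $M$ is a closed connected $d$-manifold.
Families of metrics and of smooth maps are continuous in the $C^\infty$-topology.

\section{Stretching along a partition of unity}\label{sec:stretch}

In this section, we enlarge a metric so as to make a partition of unity almost constant, while losing little scalar curvature in the spectral sense.

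A \emph{state} is a probability measure $\nu$ on $M$ with a positive $C^1$ density.
Put
\[
\cI_g(\nu)=\int\Bigl|d\log\frac{d\nu}{d\vol_g}\Bigr|_g^2\,d\nu,\qquad
\cF_g(\nu)=\cI_g(\nu)+\int\scal_g\,d\nu .
\]
For a smooth measure $\mu=e^{-f}\vol_g$, let $P(g,\mu)=\scal_g+2\Delta f-|df|^2$.
Then
\begin{equation}\label{eq:F}
\cF_g(\psi^2\mu)=\int\bigl(4|d\psi|_g^2+P(g,\mu)\psi^2\bigr)\,d\mu .
\end{equation}
Let $\cC$ be a compact convex subset of the open simplex $\{z\in\R^n\mid z_i>0,\ \sum z_i=1\}$.
For a smooth map $\rho\colon M\to\cC$ and $z\in\cC$, put
\[
I_g(\rho)=\sum_i\frac{|d\rho_i|_g^2}{\rho_i},\qquad U_z(\rho)=\sum_i\rho_i\log\frac{\rho_i}{z_i}.
\]
Both are convex in $\rho$.
Given also $W\in C^\infty(M)$ and $a>0$, define
\begin{equation}\label{eq:lambda}
\lambda(g,\rho,a)=\inf_\nu\Bigl(\cF_g(\nu)+\int\bigl(W+U_z(\rho)-aI_g(\rho)\bigr)\,d\nu\Bigr).
\end{equation}
This is the lowest eigenvalue of a Schr\"odinger operator.

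\begin{thm}\label{thm:stretch}
Let $(g,W,\rho,z,a)$ be a family of such data over a compact space, and let $a_1$ be a constant with $a\leq a_1$.
There is a deformation $(g_t,\rho_t,a_t)_{t\in[0,1]}$ of the family $(g,\rho,a)$, with $a_t$ increasing from $a$ to $a_1$, such that $g_t\geq g$, the map $\rho_t$ takes values in the convex hull of $\rho(M)$, and
\[
\lambda(g_t,\rho_t,a_t)\geq\lambda(g,\rho,a)-4d\log(1+2/a).
\]
\end{thm}

It is essential that the loss does not depend on $a_1$ or $n$, and that it is $o(1/a)$ as $a\to0$.
We begin with a stretch in one direction.
In this section, $\dv$ denotes the divergence with respect to a smooth measure $\mu$.
It does not involve the metric.

\begin{lem}\label{lem:rankone}
Let $v\in C^\infty(M)$, $q=|\nabla v|$, $\omega=(1+q^2/L^2)^{1/2}$ and $X=\nabla v/\omega$.
Let $0\leq\eta\leq1/(2L^2)$ and $g'^{-1}=g^{-1}-\eta X\otimes X$.
With $H=\dv X$ and $T=\tr(\nabla X\circ\nabla X)$, we have
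\[
P(g',\mu)\geq P(g,\mu)+\eta\bigl(T-H^2+2\dv(HX)\bigr).
\]
\end{lem}

\begin{proof}
By continuity, it suffices to work where $q\neq0$.
Let $\nn=\nabla v/q$ and $x=|X|$.
Let $\mathrm{II}$ and $\nabla^\top$ be the second fundamental form and the gradient of the level sets.
Since $\nabla_\nn\nn=\nabla^\top\log q$ and $d\log x=\omega^{-2}d\log q$,
\begin{equation}\label{eq:T}
T=x^2|\mathrm{II}|^2+2\omega^{-2}x^2|\nabla^\top\log q|^2+(\nn x)^2 .
\end{equation}
For a vector field $Z$, put $Q(Z)=(\dv Z)^2+2Z(\dv Z)$.
Locally $g=q^{-2}dv^2+\gamma_v$.
The Gauss equation and the variation formula for the mean curvature give
\[
P(g,\mu)=P_0-|\mathrm{II}|^2-|\nabla^\top\log q|^2-Q(\nn),
\]
where $P_0=P(\gamma_v,\mu/dv)$.
Passing to $g'$ preserves $\gamma_v$ and multiplies $q$, $\nn$ and $\mathrm{II}$ by $s=\sqrt{1-c^2}$, where $c^2=\eta x^2\leq1/2$.
Expanding $Q$ shows that
\[
Q(\nn)-Q(s\nn)=Q(c\nn)+(\nn c)^2+(\nn s)^2 .
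\]
Moreover, $d\log s=-\kappa\,d\log q$ with $\kappa=\omega^{-2}c^2/s^2$, and $2\kappa-\kappa^2\geq2\omega^{-2}c^2$.
Thus $P(g',\mu)-P(g,\mu)\geq\eta(T+Q(X))$.
Finally, $Q(X)=2\dv(HX)-H^2$.
\end{proof}

\begin{lem}\label{lem:step}
Fix $\cC$ and $0<a_0\leq a_1$.
There is $\delta_0=\delta_0(d,\cC,a_0,a_1)>0$ with the following property.
For $a\in[a_0,a_1]$ and $\delta\in[0,\delta_0]$, there are $g'\geq g$ and a map $\rho'$ into the convex hull of $\rho(M)$ such that
\begin{equation}\label{eq:step}
\lambda(g',\rho',a+\delta)\geq\lambda(g,\rho,a)-\frac{7d\,\delta}{a(a+2)} .
\end{equation}
They depend continuously on $(g,W,\rho,z,a,\delta)$, and equal $g$ and $\rho$ if $\delta=0$.
\end{lem}

\begin{proof}
We choose $\tau>0$ small, then $L$ large, and then $\delta_0$ small.
Constants $C$ depend only on $d,\cC,a_0,a_1$.
Constants $C_\tau$ may also depend on $\tau$, and constants $C_L$ on $\tau$ and $L$.
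We write $o(1)$ for quantities which, for fixed $\tau$, become arbitrarily small by the choice of $L$ and $\delta_0$, uniformly in all other data.

\emph{Construction.}
Let $\mu$ be the minimizer in~\eqref{eq:lambda}.
Solve $\sigma_i-\tau\dv\nabla\sigma_i=\rho_i$.
Then $\sigma$ takes values in the convex hull of $\rho(M)$.
Put $h_i=(\sigma_i-\rho_i)/\tau$ and $X_i^0=\nabla\sigma_i/\sqrt{\sigma_i}$.

We would like to stretch along the fields $X_i^0$.
They are not uniformly bounded, so we use a nonlinear substitute.
Starting from $g_0=g$, solve successively for $i=1,\dots,n$, in the metric $g_{i-1}$,
\begin{equation}\label{eq:pde}
\dv X_i=\frac{2\tilde h_i-x_i^2}{v_i},\qquad\text{where}\quad
u_i=\frac{v_i^2}4,\quad\tilde h_i=\frac{u_i-\rho_i}\tau .
\end{equation}
Here the unknown is $v_i>0$, and $\omega_i$, $X_i$, $x_i=|X_i|$, $H_i$, $T_i$ are associated to it as in Lemma~\ref{lem:rankone}.
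Then put $g_i^{-1}=g_{i-1}^{-1}-2a\delta X_i\otimes X_i$.

The right-hand side of~\eqref{eq:pde} has derivative at least $1/(2\tau)$ in $v_i$.
So the maximum principle gives uniqueness, invertibility of the linearization, and $\min\rho_i\leq u_i\leq\max\rho_i$.
At a maximum of $q=|\nabla v_i|$, we have $dx_i=0$.
Differentiating~\eqref{eq:pde} along $\nabla v_i$ there and using $x_i<L$ gives $q^2/(2\tau)\leq c\,q$, with $c$ depending only on the coefficients of the equation.
Hence the continuity method, starting from constant $\rho_i$, yields a smooth solution which depends continuously on the data.

With $\theta=a\delta/\tau$, we define
\[
g'=g_n,\qquad(a+\delta)\rho'=(a-\theta)\rho+(\theta+\delta)\sigma .
\]

\emph{The basic inequality.}
Let $\psi^2\mu$ be the minimizer for $\lambda'=\lambda(g',\rho',a+\delta)$.
Write $\av{\cdot}$ for the integral against it, and put $E=\int|d\psi|_g^2\,d\mu$.
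The old functional takes the value $\lambda+4E$ on this state.
For every vector field $Z$,
\begin{equation}\label{eq:parts}
|\av{\dv Z}|\leq2\sqrt{E\av{|Z|^2}} .
\end{equation}
We use the notation
\begin{gather*}
T_i^\circ=T_i-(\nn x_i)^2+(\nn x_i-x_i^2/v_i)^2\geq0,\qquad
G=\sum_i\av{T_i^\circ},\qquad J=\av{I_g(\sigma)},\\
\ell_i=\frac{\tilde h_ix_i^2/2-\tilde h_i^2}{u_i},\qquad
\ell_i^0=\frac{h_i|X_i^0|^2/2-h_i^2}{\sigma_i},\\
\mathsf B=\sum_i\rho_i\Bigl|d\log\frac{\rho_i}{\sigma_i}\Bigr|^2,\qquad
A_i=\frac{\nabla\rho_i}{\sqrt{\rho_i}},\qquad
\Omega=\sum_{i,j}g(A_i,X_j)^2 .
\end{gather*}
Expressions involving $\nn$ are set to zero on the critical set, where $\nabla X_i=0$ almost everywhere.
Direct computation gives
\begin{align}
T_i-H_i^2&=T_i^\circ+\ell_i+(\omega_i-1)x_i^4/v_i^2+\dv(x_i^2X_i/v_i),\label{eq:id1}\\
I_g(\rho)-I_g(\sigma)&=\mathsf B-2\tau\sum_i\ell_i^0-2\tau\dv\Bigl(\sum_ih_i\nabla\log\sigma_i\Bigr).\label{eq:id2}
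\end{align}
By convexity of $I_{g'}$, and since $\theta\leq a/2$,
\[
aI_g(\rho)-(a+\delta)I_{g'}(\rho')\geq\theta\bigl(I_g(\rho)-I_g(\sigma)\bigr)-\delta I_g(\sigma)+a^2\delta\,\Omega .
\]
Next, $\rho'-\rho=c\,h$ with $0\leq c\leq2\delta$.
Convexity of $U_z$, integration by parts, and the bound $\sum g(\nabla\sigma_i,\nabla\log\rho_i)\leq2I_g(\sigma)+C\mathsf B$ give
\[
\av{U_z(\rho')-U_z(\rho)}\geq-\delta\bigl(4J+C\av{\mathsf B}+C\sqrt{EJ}\bigr).
\]
Applying~\eqref{eq:parts} to $\sigma_i\nabla\sigma_i$ and to $v_i^2X_i$ yields
\begin{equation}\label{eq:cacc}
J\leq C_\tau(1+E),\qquad\av{x_i^2}\leq C_\tau+C_L\sqrt E .
\end{equation}
Now add up these estimates, using~\eqref{eq:F} and Lemma~\ref{lem:rankone} with $\eta=2a\delta$.
Both $X_i$ and $H_i$ are bounded by $C_L$.
So the divergence terms and the change of $|d\psi|^2$ cost at most $C_L\delta(\sqrt E+E)\leq2E+C_L\delta^2$.
For small $\tau$, we obtain
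\begin{equation}\label{eq:basic}
\begin{gathered}
\lambda'-\lambda\geq2E-C_L\delta^2+\delta\,\Xi,\\
\Xi=2aG+a^2\av\Omega+\frac a{2\tau}\av{\mathsf B}-5J+2a\sum_i\av{\ell_i-\ell_i^0}.
\end{gathered}
\end{equation}

Suppose that~\eqref{eq:step} fails.
Then $\Xi<0$, and~\eqref{eq:cacc} and~\eqref{eq:basic} give $E\leq C_\tau\delta$ and $G\leq C_\tau$.
In particular, $\av{\dv Z}=o(1)$ whenever $\av{|Z|^2}\leq C_L$.
Below, $L^2$-norms refer to $\av{\cdot}$.

\emph{Comparison with the linear equation.}
Dropping the index $i$, we have
\[
\dv\frac{x^2X}{v^2}=\frac{2\tilde hx^2}{v^3}+\frac{2x^2}{v^2}\Bigl(\nn x-\frac{x^2}v\Bigr)-(2\omega-1)\frac{x^4}{v^3}.
\]
Hence $\av{x_i^4}\leq C_\tau$.
By~\eqref{eq:T}, it follows that $\av{|\nabla x_i|^2}\leq\av{T_i}\leq C_\tau$.
So there is a Lipschitz cutoff $\chi$, supported where all $x_i\leq L^{1/3}$, such that $\av{1-\chi^2}$ and $\av{|d\chi|^2}$ are $o(1)$.

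Put $Y_i=\sqrt{u_i}X_i$.
Then $\dv Y_i=\tilde h_i+(\omega_i-1)x_i^2/2$.
On the support of $\chi$, we thus have $Y_i=\nabla u_i+o(1)$ and $\dv(Y_i-\nabla\sigma_i)=(u_i-\sigma_i)/\tau+o(1)$.
Apply~\eqref{eq:parts} to the fields $\chi^2(u_i-\sigma_i)(Y_i-\nabla\sigma_i)$ and $(1-\chi^2)\sigma_i\nabla\sigma_i$.
This gives
\[
\av{\chi^2|Y_i-\nabla\sigma_i|^2+\chi^2(u_i-\sigma_i)^2/\tau}=o(1),\qquad
\av{(1-\chi^2)|\nabla\sigma_i|^2}=o(1).
\]
Together with the bound on $\av{x_i^4}$, this shows that $u_i-\sigma_i$ and $X_i-X_i^0$ are $o(1)$ in $L^2$.
Consequently $\av{\ell_i-\ell_i^0}=o(1)$.
Since $\sum\sigma_i=1$, also $\sum u_i-1$ and $\sum Y_i$ are $o(1)$ in $L^2$.

\emph{The gain from the dimension.}
Let $F=\sum X_i\otimes X_i$ and $\tilde I=\tr_gF$.
Then $|F|^2\geq\tilde I^2/d$ and $\av{\tilde I}=J+o(1)$.
As $\av{\tilde I^2}\leq C_\tau$, we can fix $K=K(\tau)$ such that the set $\{\tilde I>K\}$ contributes at most $\tau$ to $\av{\tilde I}$.
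Let $S=\zeta(\tilde I)F$, where $\zeta$ is a cutoff which equals $1$ up to $K$ and vanishes beyond $2K$.

On $\{\tilde I\leq2K\}$, we have $\omega_i=1+o(1)$.
By~\eqref{eq:T}, the derivatives $\nabla X_i$ are bounded by $C_\tau$ in $L^2$ on this set.
So the connections of all $g_i$ agree there up to $o(1)$ in $L^2$.
The tensors $N_i=\nabla X_i-X_i\otimes X_i/v_i$ therefore satisfy, on this set,
\[
|N_i|^2\leq T_i^\circ,\qquad\sum_i\sqrt{u_i}\,N_i=\nabla\Bigl(\sum_iY_i\Bigr)-F,
\]
up to errors which are $o(1)$ in $L^1$.
Moreover, $\dv S$ is bounded by $C_\tau$ in $L^2$, since the $H_i$ are bounded by $C_\tau$ on this set.
Integration by parts thus gives $\av{S\cdot\nabla\sum Y_i}=o(1)$.
From $\sum|N_i+\sqrt{u_i}S|^2\geq0$, we conclude that
\[
G\geq\av{2S\cdot F-|S|^2}-o(1)\geq\av{\zeta(\tilde I)\tilde I^2}/d-o(1).
\]
Hence, for every function $0\leq\phi\leq1$,
\begin{equation}\label{eq:gain}
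\av{\phi\,I_g(\sigma)}\leq\sqrt{d\,G\av{\phi^2}}+2\tau .
\end{equation}

\emph{Conclusion.}
Take $\phi=1$.
As $\Xi<0$, we get $G,J\leq C$ and $\av{\mathsf B}\leq C\tau$, with constants that no longer depend on $\tau$.
Then $\av{I_g(\rho)}\leq C$, and integration by parts gives
\[
\av{|\rho-\sigma|^2}=\tau\sum_i\av{(\sigma_i-\rho_i)\dv\nabla\sigma_i}\leq C\tau .
\]
We have $\sum|A_i-X_i^0|^2\leq2\mathsf B+C|\rho-\sigma|^2I_g(\sigma)$.
So~\eqref{eq:gain} with $\phi=|\rho-\sigma|^2/2$ yields $\av{\sum|A_i-X_i|^2}\leq C\sqrt\tau$.
Pointwise,
\[
\sqrt\Omega\geq|F|-\Bigl(\tilde I\sum|A_i-X_i|^2\Bigr)^{1/2},
\]
and therefore $\av\Omega\geq J^2/d-C\tau^{1/4}$.
Altogether,
\[
\Xi\geq a(a+2)\frac{J^2}d-5J-C\tau^{1/4}\geq-\frac{25d}{4a(a+2)}-C\tau^{1/4}.
\]
For small $\tau$, this and~\eqref{eq:basic} imply~\eqref{eq:step}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stretch}]
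Apply Lemma~\ref{lem:step} a large fixed number $r$ of times, with $\delta=(a_1-a)/r$.
Up to an arbitrarily small error, the total loss is at most
\[
\int_a^\infty\frac{7d}{s(s+2)}\,ds=\frac{7d}2\log(1+2/a).\qedhere
\]
\end{proof}

\section{Localization of the Callias index}

Here we convert Theorem~\ref{thm:stretch} into a statement on the support of an index class.
Let $M$ be spin.
A metric $g$ and a smooth map $s\colon M\to\R^N$ define a Callias operator $D_g\mathbin{\hat\otimes}1+1\mathbin{\hat\otimes}c(s)$, where $c$ is self-adjoint Clifford multiplication.
A family $(g_p,s_p)_{p\in P}$ whose operators are invertible over $A\subseteq P$ has an index in complex K-theory $\KU^{N-d}(P,A)$.
If we append to $s$ a map which is constant on $M$, the index is multiplied by the pullback of the Bott class $\beta$ along this map.

Put
\[
W_s=4|s|^2-4\sqrt d\,|ds|_g,\qquad\cQ_{g,s}(\nu)=\cF_g(\nu)+\int W_s\,d\nu .
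\]
By the Lichnerowicz formula and Kato's inequality, the operator is invertible if $\inf\cQ_{g,s}>0$.
We have $W_{s\oplus s'}\geq W_s+W_{s'}$, and $W_s$ increases with $g$.
Furthermore, $\cQ_{g/t,\sqrt t\,s}=t\,\cQ_{g,s}$.
For $0<\eps\leq1$, let
\[
\Lambda_\eps=4d\log(1+2/\eps)+2 .
\]

\begin{prop}\label{prop:local}
Let $\cC$ be a compact convex body in the open simplex.
Let $P=P_0\times\cC$ be compact, with projection $z\colon P\to\cC$.
Let $(g_p,s_p)$ be a family over $P$ with $\inf\cQ_p>8d$ on a closed set $A$.
Let $\rho_p$ be a family of maps from $M$ to the interior of $\cC$, and put
\[
\lambda_p=\inf_\nu\Bigl(\cQ_p(\nu)+\int\bigl(U_z(\rho_p)-\eps I_{g_p}(\rho_p)\bigr)\,d\nu\Bigr).
\]
Then the product of the index with the Thom class of $(\cC,\partial\cC)$ comes from $\KU^*(P,P\setminus Z)$, for a compact set $Z\subseteq\{\lambda_p\leq\Lambda_\eps\}$ which is disjoint from $A$ and $P_0\times\partial\cC$.
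\end{prop}

\begin{proof}
Choose a continuous $T\colon P\to[1,\infty)$ which is very large on $A$ and equals $1$ wherever $\inf\cQ_p\leq8d$.
Replace $(g,s)$ by $(g/T,\sqrt Ts)$, and put $a=\eps/T$.
Choose a family of smooth functions $W$ with $W_s-1\leq W\leq W_s$.
Apply Theorem~\ref{thm:stretch} with $a_1=4d\kappa^2$, where $\kappa$ is large.
Since $\log T\leq T-1$, the eigenvalue~\eqref{eq:lambda} is at least
\[
\lambda_p'=\lambda_p-\Lambda_\eps+1+4d(T-1)
\]
throughout the deformation.
This bound does not depend on $\kappa$.
We take $T$ so large that $\lambda_p'>1+\max_{\cC\times\cC}U$ on $A$.

Let $(g',\rho')$ be the final data, and fix $z_0$ in the interior of $\cC$.
For $r\in[0,1]$, let $\rho^r=(1-r)\rho'+rz_0$ and $s^r=s\oplus\kappa(\rho^r-z)$.
We have $4\sqrt d\,\kappa|d\rho^r|_{g'}\leq a_1I_{g'}(\rho')+1$, so
\[
\cQ_{g',s^r}(\nu)\geq\lambda_p'-1+\int\bigl(4\kappa^2|\rho^r-z|^2-U_z(\rho')\bigr)\,d\nu .
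\]
For large $\kappa$, this is positive on $A\cup(P_0\times\partial\cC)$ for all $r$.
For $r=0$, the integrand is non-negative.
So the set $Z$ where the operator of $(g',s^0)$ is not invertible has the required properties.

It remains to identify the index of this family.
At $r=1$, it is the product of the index of $(g',s)$ with the Thom class.
The family $(g',s)$ has the original index, because $\inf\cQ_{g_t,s}\geq\lambda_p'-\max U>0$ on $A$ for all $t$.
\end{proof}

\section{States of bounded energy and entropy}

We now choose $\rho$ so that the states which realize $\lambda_p\leq\Lambda_\eps$ form a set of bounded local complexity.
Curvature plays no role in this section.

Fix a smooth state $m$.
The map $\psi^2m\mapsto\psi$ embeds the states in the unit sphere of $L^2(m)$.
Distances between states refer to this embedding, and do not depend on $m$.
Let $\KL(\nu\|w)=\int\log(d\nu/dw)\,d\nu$ and $H(\nu)=-\KL(\nu\|m)$.
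For a mixture $\nu=\int\nu_\xi\,d\pi(\xi)$, put
\[
\MI=\int\KL(\nu_\xi\|\nu)\,d\pi,\qquad
\mathcal J=\iint\Bigl|d\log\frac{d\nu_\xi}{d\nu}\Bigr|^2d\nu_\xi\,d\pi .
\]
Then
\begin{equation}\label{eq:mix}
\int H(\nu_\xi)\,d\pi=H(\nu)-\MI,\qquad\int\cI(\nu_\xi)\,d\pi=\cI(\nu)+\mathcal J .
\end{equation}

\begin{lem}\label{lem:LSI}
Let $(g_b)_{b\in B}$ be a compact family of metrics, and let $\eps>0$.
There are smooth states $y_1m,\dots,y_nm$ and a family of maps $\rho_b$ from $M$ to the open simplex such that, for all $b$ and all states $\nu$,
\[
D(\nu):=H(\nu)+2\eps\cI(\nu)+\int\Bigl(2+\sum_i\rho_i\log y_i-\eps I(\rho)\Bigr)d\nu\geq0 .
\]
\end{lem}

\begin{proof}
First we find the $y_i$ such that $\min_i\int-\log y_i\,d\nu\leq H(\nu)+\eps\cI(\nu)+1$.
If $H+\eps\cI\geq0$, then $y=1$ works.
By the Sobolev inequality, $\cI$ is bounded on the remaining states.
Their densities thus lie in a compact subset of $L^q$ for some $q>1$, on which $H$ is continuous.
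Since $H(\nu)=\inf_y\int-\log y\,d\nu$, finitely many $y$ suffice.

It remains to find $\rho_b$ such that $V_\rho=\eps I(\rho)-\sum\rho_j\log y_j$ satisfies
\begin{equation}\label{eq:minimax}
\int V_\rho\,d\nu\leq\eps\cI(\nu)-\int\log y_i\,d\nu+1\qquad\text{for all $i$ and $\nu$.}
\end{equation}
These are finitely many eigenvalue inequalities, and they are convex in $\rho$.
By a partition of unity on $B$, it suffices to solve them for a single metric, with $1/2$ in place of $1$.

Consider the weakly compact convex set of tuples $(\nu_i)$ of non-negative measures whose sum $\nu$ has mass one.
Extend $\cI$ homogeneously and lower semicontinuously.
The expression
\[
\sum_i\Bigl(\eps\cI(\nu_i)-\int\log y_i\,d\nu_i\Bigr)-\int V_\rho\,d\nu
\]
is convex and lower semicontinuous in the tuple, and concave in $\rho$.
By the minimax theorem, it suffices to show that its supremum over $\rho$ is non-negative for each tuple.
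After mixing $\rho$ with a constant, we may discard the indices with $\nu_i=0$.

Let $P_t$ be the heat semigroup, $\sigma_i=P_t\nu_i/P_t\nu$ and $\rho=P_t\sigma$.
The estimate $|dP_tu|\leq e^{ct}P_t|du|$ and~\eqref{eq:mix} give
\[
\int I(\rho)\,d\nu\leq e^{2ct}\int I(\sigma)\,dP_t\nu\leq e^{2ct}\sum_i\cI(P_t\nu_i)\leq e^{4ct}\sum_i\cI(\nu_i).
\]
As $t\to0$, we also have $\rho_i\nu\to\nu_i$ weakly.
This proves the claim.
\end{proof}

We extend $D$ homogeneously and by continuity to measures $\psi^2m$ with $\psi\in C^1$.
By~\eqref{eq:mix},
\begin{equation}\label{eq:Dmix}
0\leq\int D(\nu_\xi)\,d\pi=D(\nu)-\MI+2\eps\mathcal J .
\end{equation}

\begin{lem}\label{lem:packing}
Let $\Lambda,A\geq1$ and $\eps\Lambda\leq\gamma\leq1/8$.
Let $w$ be a smooth positive measure of mass at most one.
The states with $\cI(\nu),D(\nu)\leq\Lambda$ and $\nu\{d\nu/dw>A\}\leq\gamma$ can be covered by $J(\gamma,\Lambda,A)$ sets of diameter at most $26\sqrt\gamma$.
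\end{lem}

\begin{proof}
Let $\nu_j=\psi_j^2m$, for $1\leq j\leq J$, be such states with mutual distances at least $13\sqrt\gamma$.
We must bound $J$.
Write $\mathbb E$ for the mean over $j$, and put $\bar\nu=\mathbb E\nu_j$ and $r_j=d\nu_j/d\bar\nu$.
Where $r_j>A/\gamma$, either $\nu_j>Aw$ or $\bar\nu<\gamma w$.
Hence $\mathbb E\,\nu_j\{r_j>A/\gamma\}\leq2\gamma$.

We first cut off these tails.
Let $\vartheta_j$ be a smooth $1$-Lipschitz function of $\log r_j$ which rises from $0$ to $\pi/2$ on $[\log(A/\gamma),\log(A/\gamma)+2]$.
Put $\psi_j'=\psi_j\cos\vartheta_j$ and $\nu_j'=\psi_j'^2m$.
By~\eqref{eq:mix}, we have $\mathbb E\int|d\vartheta_j|^2d\nu_j\leq\Lambda$.
Apply~\eqref{eq:mix} and~\eqref{eq:Dmix} to $\nu_j=\cos^2\vartheta_j\,\nu_j+\sin^2\vartheta_j\,\nu_j$.
This gives
\[
\mathbb E\,\cI(\nu_j')\leq5\Lambda,\qquad\mathbb E\,D(\nu_j')\leq\Lambda+1,\qquad\mathbb E\,\|\psi_j-\psi_j'\|^2\leq2\gamma .
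\]
The measure $\nu'=\mathbb E\nu_j'$ is positive and has mass at least $3/4$.
Since $\nu_j'\leq e^2(A/\gamma)\bar\nu$, the term $\MI$ of this mixture is bounded in terms of $A/\gamma$.
So~\eqref{eq:Dmix} gives $D(\nu')\leq\Lambda'$ for some $\Lambda'=\Lambda'(\gamma,\Lambda,A)$.

Define a unit vector $\Theta\colon M\to\R^J$ by $\Theta_j^2=J^{-1}d\nu_j'/d\nu'$.
Then $4\int|d\Theta|^2d\nu'\leq5\Lambda$.
The matrix $\int\Theta\otimes\Theta\,d\nu'$ is $1/J$ times the Gram matrix of the $\psi_j'$.
Let $\Pi$ be its spectral projection onto $[0,\eta)$, and put $e_\eta=\int|\Pi\Theta|^2d\nu'$.
Then $e_\eta$ is the mean squared distance of the $\psi_j'$ from a subspace $V\subseteq L^2(m)$ with $\dim V\leq1/\eta$.

Normalize $\nu'$, and decompose it according to the observation $\xi=\kappa\Pi\Theta(x)+\mathsf g$, where $\mathsf g$ is an independent standard Gaussian vector.
For this mixture, $\mathcal J=\kappa^2\int|d\Pi\Theta|^2$.
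Also, $\MI$ equals $\frac{\kappa^2}2\int|\Pi\Theta|^2$ minus the relative entropy of $\xi$ with respect to $\mathsf g$.
By Jensen's inequality, this relative entropy is at most
\[
\log\iint\exp\bigl(\kappa^2\,\Pi\Theta(x)\cdot\Pi\Theta(x')\bigr).
\]
The inner product is bounded by $1$ and has mean square at most $2\eta$.
So the last expression is at most $1$ if $\eta=\eta(\kappa)$ is small.
Now~\eqref{eq:Dmix} gives
\[
\tfrac12\kappa^2e_\eta\leq\Lambda'+1+\tfrac52\eps\Lambda\kappa^2 .
\]
With $\kappa^2=2(\Lambda'+1)/\gamma$, we get $e_\eta\leq6\gamma$.
Thus the mean squared distance of the $\psi_j$ from $V$ is at most $16\gamma$, and half of them lie within $6\sqrt\gamma$ of $V$.
Their projections are $\sqrt\gamma$-separated in the unit ball of $V$.
This bounds $J$.
\end{proof}

A state may still be a superposition of two almost unrelated pieces.
The map $\varphi$ in the next proposition serves to exclude this.

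\begin{prop}\label{prop:states}
For each $\delta>0$, there are $\eps$ and $J$, depending only on $d$ and $\delta$, with the following property.
Let $g_b$ and $\rho_b$ be as in Lemma~\ref{lem:LSI}, and let $\cC$ be a compact subset of the open simplex.
There is a family of smooth maps $\varphi_{b,z}\colon M\to\R^{n_1}$ over $B\times\cC$ such that, with
\[
\mathcal E_{b,z}(\nu)=\tfrac34\cI(\nu)+\Var_\nu(\varphi_{b,z})+\int\bigl(U_z(\rho_b)-\eps I(\rho_b)\bigr)\,d\nu,
\]
the following holds.
\begin{enumerate}
\item[\textup{(i)}] All states satisfy $4\sqrt d\int|d\varphi_{b,z}|\,d\nu\leq\frac14\cI(\nu)+1$ and $\mathcal E_{b,z}(\nu)\geq-2$.
\item[\textup{(ii)}] Let $\mathcal S_b$ be the set of states with $\mathcal E_{b,z}(\nu)\leq\Lambda_\eps+2$ for some $z\in\cC$.
Each subset of $\mathcal S_b$ of diameter at most $1$ is covered by $J$ sets of diameter at most $\delta$.
\end{enumerate}
\end{prop}

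\begin{proof}
Choose $\gamma$ so small that $\delta_1=26\sqrt\gamma$ and $\gamma_2=33\delta_1$ satisfy $\gamma_2\leq1/8$ and $26\sqrt{\gamma_2}\leq\delta$.
Put $\Lambda=2\Lambda_\eps+8$.
As $\eps\Lambda_\eps\to0$ for $\eps\to0$, we can fix $\eps$ with $2\eps\Lambda\leq\gamma$.

Let $w_z=\sum z_iy_im$.
Jensen's inequality gives $U_z(\rho)\geq\sum\rho_i\log y_i-\log\sum z_iy_i$, and hence
\[
\mathcal E_{b,z}(\nu)\geq\tfrac12\cI(\nu)+\Var_\nu(\varphi_{b,z})+\KL(\nu\|w_z)+D(\nu)-2 .
\]
So $\mathcal E\geq-2$.
If $\mathcal E_{b,z}(\nu)\leq\Lambda_\eps+2$, then $\cI$, $\Var$, $\KL$ and $D$ are all at most $\Lambda$.

Note that $\nu\{d\nu/dw>A\}\leq(\KL(\nu\|w)+1)/\log A$.
So for each $(b_0,z_0)$, Lemma~\ref{lem:packing} covers the states with $\cI,D,\KL(\cdot\|w_{z_0})\leq2\Lambda$ by $J_1=J_1(d,\delta)$ sets of diameter at most $\delta_1$.
Put $\kappa^2=\Lambda/\delta_1$ and $K=256d\kappa^2J_1$.
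Call a smooth function $\phi\colon M\to[0,1]$ \emph{$K$-slow} if
\[
K\int|d\phi|^2d\nu\leq\cI(\nu)+1\qquad\text{for all states }\nu .
\]
For each of the $J_1$ sets, choose if possible a function which is $2K$-slow for $g_{b_0}$ and has variance greater than $2\delta_1$ in some state of the set.
Its variance then exceeds $\delta_1$ on the whole set.

For $(b,z)$ near $(b_0,z_0)$, the chosen functions are $K$-slow for $g_b$.
Likewise, functions that are $4K$-slow for $g_b$ are $2K$-slow for $g_{b_0}$, and the bounds $\Lambda$ at $(b,z)$ imply the bounds $2\Lambda$ at $(b_0,z_0)$.
Take a finite partition of unity $(\theta_l)$ on $B\times\cC$ subordinate to such neighbourhoods.
Let the components of $\varphi_{b,z}$ be all the chosen functions, multiplied by $\kappa\sqrt{\theta_l(b,z)}$.
Then (i) holds by the choice of $K$.
By the choice of $\kappa$,
\begin{equation}\label{eq:unsplit}
\Var_\nu(\phi)\leq2\delta_1\qquad\text{for all $\nu\in\mathcal S_b$ and all $\phi$ that are $4K$-slow for $g_b$.}
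\end{equation}

To prove (ii), let $\nu=\psi^2\vol$ and $\nu'=\psi'^2\vol$ be states in $\mathcal S_b$ at distance at most $1$.
Then $\int\psi\psi'\geq1/2$.
Put $\tau=\delta_1/(4\Lambda)$ and $u=(1-\tau\Delta)^{-1}e^{\tau\Delta}\psi$, and define $u'$ in the same way.
Then $u>0$, $\|u\|\leq1$ and $\|u-\psi\|^2\leq\tau\Lambda$.
Since $\Delta\log u+|d\log u|^2\leq1/\tau$, every state $\nu''$ satisfies
\[
\int|d\log u|^2d\nu''\leq\cI(\nu'')+2/\tau ,
\]
and similarly for $u'$.
So for large $A=A(d,\delta)$, there is a $4K$-slow function $\phi$ of $\log(u'/u)$ which vanishes where $u'\leq\sqrt Au$ and equals $1$ where $u'\geq Au$.

The set $\{u'>\sqrt Au\}$ contributes at most $A^{-1/2}+\sqrt{\delta_1}\leq1/4$ to $\int\psi\psi'$.
Hence $\nu'\{\phi=0\}\geq1/16$, and~\eqref{eq:unsplit} gives $\nu'\{\phi=1\}\leq32\delta_1$.
Also $\nu'\{\psi'>2u'\}\leq4\tau\Lambda=\delta_1$.
Thus $\nu'\{\psi'>2Au\}\leq\gamma_2$.
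The measure $w=u^2\vol$ does not depend on $\nu'$, so (ii) follows from Lemma~\ref{lem:packing}.
\end{proof}

\section{Spectra of bounded length}

We say that a spectrum has \emph{length at most $\ell$} if it is an iterated extension of $\ell$ suspension spectra of pointed spaces.
In this section, we show that sets of bounded local complexity give rise to such spectra, and we study maps from lens spaces into them.
Quotients of spaces are to be read as mapping cones.

\begin{prop}\label{prop:length}
There is an absolute constant $\delta>0$ such that, for each $J$, there are $N_0$ and $\ell$ with the following property.
Let $B$ be a smooth manifold without boundary.
Let $Z\subseteq B\times\R^n$ be compact, with fibres $Z_b$ in the unit ball.
Suppose that the intersection of $Z_b$ with any ball of radius $1/4$ is covered by $J$ sets of diameter at most $\delta$.

Then there is a continuous fibrewise map $Z\to B\times\R^n$, moving points by at most $1/100$, whose image $Z'$ has the following property.
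For every open $O\subseteq B\times\R^n$, the spectrum $\Sigma^{N_0-n}\Sigma^\infty\bigl(O/(O\setminus Z')\bigr)$ has length at most $\ell$.
\end{prop}

\begin{proof}
Take counting measures on maximal $2\delta$-separated subsets of finitely many fibres, and combine them by a smooth partition of unity on $B$.
We get measures $\mu_b$ on the unit ball, depending smoothly on $b$.
They give mass at most $J$ to each ball of radius $1/4$, and mass at least $1$ to the $3\delta$-ball about each point of $Z_b$.

Let $\vartheta$ be smooth and non-increasing, equal to $1$ up to $0$ and to $0$ beyond $1/100$.
Define symmetric matrices
\begin{gather*}
C_r(b,y)=\int\vartheta(|y-x|^2-r)\,x\otimes x\,d\mu_b(x),\\
A_r=C_r(C_r+\delta^2)^{-1},\qquad A=100\int_{1/100}^{2/100}A_r\,dr .
\end{gather*}
Then $0\leq A\leq1$ and $\tr A\leq J/\delta^2$.
Let $\partial$ be a unit derivative in $y$.
We have $\pm\partial C_r\leq\partial_rC_r$, hence $\pm\partial A_r\leq\partial_rA_r$, and so
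\[
\pm\partial A\leq100(1-A_{1/100}).
\]

Let $x_0\in Z_b$ and $|y-x_0|\leq1/20$.
Then $C_r\geq\bar x\otimes\bar x$, where $\bar x$ is the mean of $\mu_b$ over the $3\delta$-ball about $x_0$.
It follows that $|(1-A_r)^{1/2}x_0|\leq4\delta$.
Therefore $\|\partial A\|\leq100$, and both $|Ax_0-x_0|$ and $|(\partial A)x_0|$ are $O(\delta)$.
Fix a compactly supported smooth function $\theta$ with $\theta=0$ on $[0,1/2]$ and $\theta(1)=1$.
Fourier inversion and Duhamel's formula for $\partial e^{itA}$ give
\begin{equation}\label{eq:theta}
|\theta(A)x_0-x_0|+|(\partial\theta(A))x_0|\leq C\delta
\end{equation}
with an absolute constant $C$.
So for small $\delta$, the map $y\mapsto\theta(A(b,y))x_0$ is a contraction of the $1/100$-ball about $x_0$.
We send $x_0$ to its fixed point.

At most $N_0=\lceil4J/\delta^2\rceil$ eigenvalues of $A$ lie in $[1/4,1]$.
Fix distinct $r_0,\dots,r_{N_0}\in[1/4,1/2]$.
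The open sets $O_j$ on which $r_j$ is not an eigenvalue cover $B\times\R^n$.
On $O_j$, let $\Pi$ be the spectral projection of $A$ onto $[0,r_j)$.
Its kernel is a bundle $\gamma$ of rank at most $N_0$.

Since $\Pi\theta(A)=0$, the section $\Pi y$ of $\gamma^\perp$ vanishes on $Z'$.
At a point $y=\theta(A)x_0$ of $Z'$, differentiating this identity gives $(\partial\Pi)y=-\Pi(\partial\theta(A))x_0$.
This is small by~\eqref{eq:theta}, so the section is transverse there.
Hence $Z'\cap O_j$ lies in a submanifold $Q$ with normal bundle $\gamma^\perp$.
For open $O\subseteq O_j$, the spectrum $\Sigma^{-n}\Sigma^\infty(O/(O\setminus Z'))$ is therefore the relative Thom spectrum of $-\gamma$ over the pair $(Q\cap O,(Q\cap O)\setminus Z')$.

There is a cofibre sequence $S(\gamma)^{-\gamma}\to Q^{-\gamma}\to\Sigma^\infty Q_+$, and similarly for pairs.
Over the sphere bundle $S(\gamma)$, the bundle $\gamma$ splits off a trivial line.
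By induction on the rank, the $N_0$-fold suspension of the Thom spectrum has length at most $N_0+1$.
For general $O$, the Mayer--Vietoris sequences of the cover $(O_j)$ give the claim, with $\ell=2^{N_0+1}(N_0+1)$.
\end{proof}

Let $p$ be a prime, and let $\Lens_K=S^{2K+1}/(\Z/p)$ be the $(2K+1)$-skeleton of $\mathrm B\Z/p$.
Let $\mathcal A$ be the mod $p$ Steenrod algebra.
If $U$ is an unstable $\mathcal A$-module, then the $s$-th derived functor of destabilization takes $\Sigma^{1-s}U$ to the suspension of an unstable module.
This is due to Lannes and Zarati~\cite{LZ}, and to Zarati for odd $p$; see also~\cite{Pow}.
The unstable module $H^*(\mathrm B\Z/p;\mathbb F_p)$ is injective and contains no non-zero suspension~\cite{Sch}.
Together, these facts give the weak Segal conjecture
\begin{equation}\label{eq:LZ}
\operatorname{Ext}^s_{\mathcal A}\bigl(\Sigma^{1-s}U,H^*(\mathrm B\Z/p;\mathbb F_p)\bigr)=0\qquad\text{for all }s\geq0 .
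\end{equation}
We need a uniform version for finite skeleta.

\begin{lem}\label{lem:segal}
For all $\ell$ and $K_0$, there is $K\geq K_0$ with the following property.
If a class in $\KU^0(\Lens_K)$ factors through a stable map $\Sigma^\infty\Lens_{K+}\to\Sigma Y$, where $Y$ has length at most $\ell$, then it restricts to zero on $\Lens_{K_0}$.
\end{lem}

\begin{proof}
Use coefficients in $\mathbb F_p$.
Consider the class of $\mathcal A$-modules which have a filtration of length $\ell$ with unstable quotients.
It contains $H^*Y$ and is closed under degreewise products.
All its members $U$ satisfy~\eqref{eq:LZ}.

Let $T^s_K(U)$ be the degree zero part of $\operatorname{Tor}^{\mathcal A}_s(H_*\Lens_K,\Sigma^{1-s}U)$, with homology in non-positive degrees.
The relevant part of the bar complex consists of finite sums of graded pieces of $U$.
So $T_K^s$ commutes with products.
Moreover, $T^s_K(H^*Y)$ is the dual of the term $E_2^{s,s}$ in the Adams spectral sequence for maps $\Sigma^\infty\Lens_{K+}\to\Sigma Y$.
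Finally, the dual of $\operatorname{colim}_KT_K^s(U)$ is the group in~\eqref{eq:LZ}, so this colimit vanishes.

For given $s$ and $K'$, there is therefore a single $K$ such that $T^s_{K'}(U)\to T^s_K(U)$ is zero for all $U$ in the class.
Indeed, otherwise the product of counterexamples for all $K$ would have an element which survives to the colimit.
So restriction from $\Lens_K$ to $\Lens_{K'}$ takes maps of Adams filtration $s$ to maps of filtration at least $s+1$.
Iterating, we can make the filtration on $\Lens_{K_0}$ as large as we like.

As $\Sigma Y$ is connected, the given class lifts to reduced connective K-theory, with at least the same filtration.
But $\widetilde{\mathrm{ku}}{}^0(\Lens_{K_0})$ is a finite $p$-group, so its Adams filtration is eventually zero.
\end{proof}

\section{The index of a controlled family}

We now combine the preceding sections.
Let $M$ be spin.
For $Q\geq1$, let $h_Q$ be the odd solution of
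\[
h'=c+\frac{h^2}{2\sqrt d\,(1+h^2/Q)} .
\]
Here $c=c(d)$ is so large that $h_Q(1/100)\to\infty$ as $Q\to\infty$.
Extend $h_Q$ radially to a self-map of $\R^N$, and put $c_d=4\sqrt d\,c$.
Let $f\colon M\to\R^N$ satisfy $|df|\leq1$, and let $s=h_Q(f-v)$ with $v\in\R^N$.
Since $h_Q$ is convex on $[0,\infty)$, we have
\begin{equation}\label{eq:mass}
W_s\geq2|s|^2-c_d|df| .
\end{equation}

A \emph{controlled family} over a pair $(B,A)$ consists of metrics $g_b$ and maps $f_b\colon M\to\R^N$ with $|df_b|_{g_b}\leq1$, such that
\[
\scal_{g_b}>c_d|df_b|\quad\text{on }\{|f_b|\leq2\},\qquad\text{for all }b\in A .
\]
Its \emph{index} in $\KU^{N-d}(B,A)$ is that of $(g_b,h_Q(f_b))$ for large $Q$.
It is well defined and homotopy invariant by~\eqref{eq:mass}.
If $B$ is an infinite CW complex, we let $Q$ depend continuously on $b$.

\begin{thm}\label{thm:bounded}
For each $d$, there are $N_0$ and $\ell$ with the following property.
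Consider a controlled family on a closed connected spin $d$-manifold over $(B,\partial B)$, where $B$ is a compact smooth manifold.
Then its index factors through a stable map $\Sigma^\infty(B/\partial B)\to\Sigma^{N-N_0}Y$, where $Y$ has length at most $\ell$.
\end{thm}

\begin{proof}
Take $\delta$ from Proposition~\ref{prop:length}, then $\eps$ and $J$ from Proposition~\ref{prop:states}, and then $N_0$ and $\ell$ from Proposition~\ref{prop:length}.
Let $x$ be the index.

Choose a continuous $t\colon B\to(0,\infty)$ such that $t(\scal-c_d|df|)$ on $\{|f|\leq2\}$ is at least $-1$ for all $b$, and at least $8d+2$ for $b\in\partial B$.
For $v$ in the unit disc $D^N$, let $s=h_Q(f_b-v)$ and $V=t(\scal+W_s)$.
By~\eqref{eq:mass}, for large $Q$ the same lower bounds hold for $V$ on all of $M$, and
\begin{equation}\label{eq:confine}
V\geq10^4(\Lambda_\eps+4)\quad\text{where }|f_b-v|\geq1/100 .
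\end{equation}

Apply Lemma~\ref{lem:LSI} and Proposition~\ref{prop:states} to the metrics $g_b/t$.
Here $\cC$ is a convex body which contains all values of the $\rho_b$ in its interior.
Let $D'\subseteq\R^{n_1}$ be a large disc.
Over $P=B\times D^N\times D'\times\cC$, with coordinates $(b,v,v',z)$, consider the family
\[
\bigl(g_b/t,\ \sqrt t\,s\oplus(\varphi_{b,z}-v')\bigr).
\]
By Proposition~\ref{prop:states}(i),
\begin{equation}\label{eq:Q}
\cQ(\nu)\geq\tfrac34\cI(\nu)-1+\int\bigl(V+4|\varphi_{b,z}-v'|^2\bigr)\,d\nu .
\end{equation}
So $\inf\cQ>8d$ if $b\in\partial B$ or $v'\in\partial D'$.
This remains true while $\varphi$ is scaled down to zero.
Hence the index of the family is the product of $x$ with the Thom class of $D'$.

Proposition~\ref{prop:local} now provides a class $\xi\in\KU^*(P,P\setminus Z)$ such that $x$ is the integral of $\xi\cdot v^*\beta$ over the fibres of $P\to B$.
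For $p\in Z$, let $\nu_p=\psi_p^2m$ be the state which realizes $\lambda_p\leq\Lambda_\eps$.
It is the ground state of a Schr\"odinger operator with continuous potential, so $\psi_p\in L^2(m)$ depends continuously on $p$.
By~\eqref{eq:Q}, we have $\nu_p\in\mathcal S_b$ and $\int(V+1)\,d\nu_p\leq\Lambda_\eps+4$.
Thus~\eqref{eq:confine} gives
\begin{equation}\label{eq:position}
\nu_p\{|f_b-v|\geq1/100\}\leq10^{-4}.
\end{equation}

Choose a subspace $\R^{n_2}\subseteq L^2(m)$ within $1/100$ of all $\psi_p$, and project orthogonally onto it.
By Proposition~\ref{prop:states}(ii), the resulting image of $Z$ in $\mathring B\times\R^{n_2}$ satisfies the hypothesis of Proposition~\ref{prop:length}.
We obtain a fibrewise surjection $\Phi\colon Z\to Z'$ with $\|\Phi(p)-\psi_p\|\leq1/50$.

Let $\hat f_b$ be the composition of $f_b$ with the radial retraction onto the ball of radius $2$.
For $y\in\R^{n_2}$, put $\bar f(b,y)=\int\hat f_b\,y^2\,dm$.
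By~\eqref{eq:position}, we have $|\bar f\circ\Phi-v|<1/10$ on $Z$.
Let $O=\{|\bar f|<1/2\}\subseteq\mathring B\times\R^{n_2}$.
Then $\Phi^{-1}(O)$ lies in the interior of $P$, and $\Phi$ is proper over $O$.
So we may push $\xi$ forward: extend $\Phi$, multiply by the Thom class of its graph, and integrate over the fibres of $P$.
This gives a class $\xi'\in\KU^{n_2-d}(O,O\setminus Z')$.

The linear homotopy from $v$ to $\bar f\circ\Phi$ and the projection formula show that $x$ is the fibre integral of $\xi'\cdot\bar f^*\beta$.
In other words, $x$ factors through the stable map
\[
\Sigma^\infty(B/\partial B)\to\Sigma^{-n_2}\Sigma^\infty\bigl(O/(O\setminus Z')\bigr)\wedge\R^N/(\R^N\setminus0)
\]
given by $\bar f$ and the collapse onto a neighbourhood of the compact set $Z'\cap\bar f^{-1}(0)$.
The target has the required form by Proposition~\ref{prop:length}.
\end{proof}

\section{A geometric delooping}\label{sec:deloop}

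In this section, we construct a controlled family over an approximate $N$-fold delooping of a connected cover of $\Riem^+(S^d)$.
Let $d\geq7$ and $M=S^{d-2}\times S^2$.
Let $g_0$ be the product of a metric on $S^{d-2}$ with the round metric of a sufficiently small radius $r_0$ on $S^2$.

We use Chernysh's form of the surgery theorem~\cite{Che}, see~\cite[Theorem~1.2]{EF}.
It concerns a closed submanifold of codimension at least three with trivialized normal bundle.
Fix a psc metric on a tubular neighbourhood which is a product with a torpedo metric in the normal direction.
The theorem says that the inclusion of the psc metrics with this standard form is a weak equivalence.
In particular, a surgery induces a weak equivalence if both it and its inverse have codimension at least three.

Let $\cD\simeq\Riem^+(S^d)$ be the space of psc metrics on the disc which are completed by a torpedo hemisphere.
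Let $g$ be a psc metric on a connected oriented manifold.
We can make $g$ a torpedo on a small disc and then replace this torpedo by elements of $\cD$.
This defines a map $\iota_g$ from $\cD$ to the space of psc metrics, whose homotopy class depends only on the path component of $g$.
We call $g$ a \emph{generator} if $\iota_g$ is a weak equivalence.
For $h,h'\in\cD$, we have $\iota_{\iota_g(h)}\simeq\iota_g\iota_h$.
We also have $\iota_h\iota_{h'}\simeq\iota_{h'}\iota_h$, because connected sum is homotopy commutative~\cite{Wal2}.

\begin{lem}\label{lem:boxes}
Let $V\subseteq S^{d-2}$ be a compact simply connected submanifold of codimension zero, and suppose that the metric is a product near $\partial V$.
Let $\Riem(V)$ be the space of psc metrics on $M$ which agree with $g_0$ outside $V\times S^2$.
Then $\iota_{g_0}\colon\cD\to\Riem(V)$ is a weak equivalence.
\end{lem}

\begin{proof}
Filling in $\partial V\times D^3$ gives $\Riem(V)\simeq\Riem^+(\partial(V\times D^3))$, by the surgery theorem.
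The manifold $\partial(V\times D^3)$ is simply connected and spin null-bordant.
So it is obtained from $S^d$ by surgeries of the above kind, which can be performed away from a disc.
Hence $\Riem(V)$ contains a generator $e$.

Next, $g_0$ is a generator of $\Riem^+(M)$.
Indeed, it is isotopic to a product of round metrics.
Surgery on $\{\mathrm{pt}\}\times S^2$ turns this into a mixed torpedo metric on $S^d$, which is isotopic to the round one~\cite{Wal1}.

Up to isotopy, we can thus write $g_0=\iota_e(h)$ in $\Riem(V)$ and $e=\iota_{g_0}(h')$ in $\Riem^+(M)$.
Then $\iota_{g_0}\simeq\iota_{g_0}\iota_{h'}\iota_h$ as maps to $\Riem^+(M)$, so $\iota_{h'}\iota_h$ is a weak equivalence.
By commutativity, so is $\iota_h$.
Hence $\iota_{g_0}\simeq\iota_e\iota_h$ is a weak equivalence to $\Riem(V)$.
\end{proof}

This identifies $\pi_k(\Riem(V),g_0)$ with $\pi_k(\Riem^+(S^d),g_\circ)$, compatibly with inclusions.
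The identification respects $\St$ and $\inddiff$.
Indeed, suppose that two psc metrics agree outside a compact piece and are cylindrical near its boundary.
Then their difference class depends only on that piece, by gluing along the cylinder.

\subsection*{Boxes and walls}
Fix $N\geq1$, $m\geq2$ and a large integer $L$.
Since $d-2\geq5$, we can embed the $2$-skeleton of the cubical complex $[1,L+1]^N$ in $S^{d-2}$.
Let $x\colon S^{d-2}\to\R^N$ be a smooth map which approximates the coordinates of this complex within $1/10$.

A \emph{box} is a product $Q=\prod[a_i+1,b_i]$ with integers $0\leq a_i<b_i\leq L+1$.
Its $2$-skeleton is simply connected.
Choose smooth regular neighbourhoods $V_Q\subseteq S^{d-2}$ of these $2$-skeleta such that $V_{Q'}\subseteq V_Q$ for $Q'\subseteq Q$, the set $x(V_Q)$ lies within $1/5$ of $Q$, and the boundaries cross normally.
By the last condition, there is a metric on $S^{d-2}$ which is a product near every $\partial V_Q$.
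One builds it by induction over the multiple intersections, starting with the deepest.

Let $\chi\colon\R\to[-4,4]$ be smooth, equal to $-4$ below $-1/5$ and to $4$ above $1/5$.
Let $\vartheta$ be smooth, zero on $[0,1/(4L)]$, and with positive derivative beyond.
For $t=(t^i_a)\in(\Delta^L)^N$, define $f_t\colon M\to\R^N$ by
\[
f_t^i=\sum_{a=0}^L\vartheta(t_a^i)\,\chi(x_i-a-\tfrac12)\Big/\sum_{a=0}^L\vartheta(t_a^i).
\]
Call the wall $x_i=a+\frac12$ \emph{active} if $t^i_a>0$.
Let $\mathcal V\subseteq(\Delta^L)^N\times S^{d-2}$ be the closed set of pairs $(t,y)$ such that $y\in V_Q$ for a box $Q$ which meets no active wall.
It is disjoint from the support of $df_t$.
Fix a smooth function $0\leq\omega\leq1$ which vanishes near $\mathcal V$ and equals $1$ near that support.

Scale the metric on $S^{d-2}$ so that $|df_t|\leq1$.
Then take $r_0$ so small that Lemma~\ref{lem:boxes} applies to all $V_Q$, that $\scal_{g_0}>c_d$, and that the warped products
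\begin{equation}\label{eq:warp}
g_{S^{d-2}}+r^2g_{S^2},\qquad r=(1-\omega_t)r_0+\omega_tr_1,
\end{equation}
have scalar curvature at least $r^{-2}$ for all $0<r_1\leq r_0$.
The last condition can be met because $|dr|$ and $|\Delta r|$ are $O(r_0)$.

\subsection*{The parameter space}
Let $\mathcal S(Q)$ be the realization of the simplicial set of singular simplices in $\Riem(V_Q)$ whose $(m-1)$-skeleton maps to $g_0$.
It is an $(m-1)$-connected cover.
For a tuple $T=(T_1,\dots,T_N)$ of non-empty subsets of $\{0,\dots,L+1\}$, put $X_T=\prod\mathcal S(Q)$.
The product runs over the boxes for which $a_i,b_i$ are consecutive in $T_i$ for all $i$.
The corresponding sets $V_Q$ are disjoint, so a point $y\in X_T$ determines a psc metric $g_y$ on $M$.

For $T'\subseteq T$, there is a map $X_T\to X_{T'}$.
It superposes the metrics within each larger box and forgets the boxes which lie in none.
Let
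\[
X=\Bigl(\coprod_{T_i\subseteq\{0,\dots,L\}}X_T\times\Delta^{T_1}\times\dots\times\Delta^{T_N}\Bigr)\Big/\sim
\]
be the realization.
The base points form a contractible subspace $(\Delta^L)^N$.
The tuple with all $T_i=\{0,1\}$ has a single box $Q_0$.
It gives a map $[0,1]^N\times\mathcal S(Q_0)\to X$, and thereby suspension homomorphisms
\[
\sigma\colon\pi_k(\Riem^+(S^d),g_\circ)\to\pi_{k+N}(X),\qquad k\geq m .
\]

\begin{lem}\label{lem:deloop}
Let $j\leq L$.
Then $\pi_j(X)=0$ for $j<m+N$, and $\sigma$ is an isomorphism onto $\pi_j(X)$ otherwise.
\end{lem}

\begin{proof}
First consider a contravariant functor $T\mapsto Y_T$ of one variable, with values in pointed connected spaces.
Suppose that $Y_T\to\prod_{a\in T\setminus\{b\}}Y_{\{a,b\}}$ is a weak equivalence for all $b\in T$.
Realize $T\mapsto Y_{T\cup\{L+1\}}$ over the subsets $T\subseteq\{0,\dots,L\}$.
The result is equivalent to the join of the $L+1$ spaces $Y_{\{a,L+1\}}$, so it is $L$-connected.
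The transformation $Y_{T\cup\{L+1\}}\to Y_T$ is homotopy cartesian.
Hence the map of realizations has homotopy fibre $Y_{\{0,L+1\}}$.
The long exact sequence shows that the suspension $\pi_{j-1}(Y_{\{0,1\}})\to\pi_j|Y|$ is bijective for $j\leq L$.

By Lemma~\ref{lem:boxes}, the group $\pi_k(X_T)$ is a sum of copies of $\pi_k\mathcal S(Q_0)$, one for each box.
The structure maps add or forget entries.
So the hypothesis holds in each variable.
After realizing one variable, it continues to hold in the others on homotopy groups up to degree $L$, by naturality of the suspension.
We pass to Postnikov truncations and proceed with the next variable.
\end{proof}

Let $\kappa$ be a smooth cutoff on $\R^N$ which equals $1$ up to radius $5/2$ and vanishes beyond radius $3$.
To a point $(y,t)\in X$, assign the map $f_t$ and the metric
\[
g=g_0+\kappa(f_t)(g_y-g_0).
\]
This is well defined.
Indeed, if a box $Q$ is forgotten, then all active walls in some direction $i$ lie on one side of it, so $|f_t^i|=4$ on $V_Q\times S^2$.
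The linear paths from $g_0$ to $g$ form a controlled family over $X\times([0,1],\{0,1\})$.
Denote its index by $x_X\in\widetilde\KU{}^{N-d-1}(X)$.

\begin{lem}\label{lem:classes}
Let $k\geq m$ and $\phi\in\pi_k(\Riem^+(S^d),g_\circ)$.
\begin{enumerate}
\item[\textup{(i)}] Up to sign, the pullback of $x_X$ along $\sigma(\phi)$ is the complexification of $\inddiff(\phi)$.
\item[\textup{(ii)}] If $\sigma(\phi)$ vanishes in $\Omega^{\mathrm{spin}}_{k+N}(X)$, then $\St(\phi)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Over $[0,1]^N\times S^k$, the metric differs from $g_0$ only on $V_{Q_0}\times S^2$.
There $f_t$ is a constant $f^0(t)$, and $f^0$ has a single zero, which is non-degenerate.
The linear homotopy from $f_t$ to $f^0(t)$ runs through controlled families.
This proves (i).

For (ii), extend the map $[0,1]^N\times S^k\to X$ to $S^N\times S^k$.
Over the complementary disc, use a map to $(\Delta^L)^N$ which does not depend on $S^k$.
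The result is bordant to $\sigma(\phi)$, so it extends over a compact spin manifold $W$.
We may assume that the data $(g_w,t(w))$ are smooth in $w\in W$, that they are constant along a collar, and that $g_w=g_0$ where $\omega>0$.

Let $\Sigma\subseteq W\times M$ be the preimage under $f$ of a regular value near $0$.
It is a compact spin manifold of the form $\Sigma_0\times S^2$.
In the metric $g_w$, replace $g_0$ by~\eqref{eq:warp} where $\omega>0$.
Restrict $R^2g_W+g_w$ to $\Sigma$, where $g_W$ is a product metric near $\partial W=S^N\times S^k$.

Near the closure of $\{\omega<1\}$, the map $f$ is locally a function of $w$ alone.
There $\Sigma$ is locally the product of a submanifold of $W$ with an open subset of $M$.
So the metric has psc on this part for large $R$, uniformly in $r_1$ by the formula for warped products.
On the remaining part, it is a product with a sphere of radius $r_1$.
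Thus it has psc everywhere if we then take $r_1$ small.

The same construction applies with $g_0$ in place of $g_w$.
We obtain two psc metrics on $\partial\Sigma$ which both extend over $\Sigma$, so their difference class is zero.
They agree outside $S^k\times V_{Q_0}\times S^2$ and are cylindrical near its boundary.
On this piece, they are given by $\phi$ and by the constant family.
Hence their difference class is $\pm\St(\phi)$.
\end{proof}

\section{Proof of main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\ker(\St)\otimes\Z_{(p)}$ vanishes in all degrees $k\geq m$ with $k+d\equiv2\bmod4$.
After increasing $m$, we may assume that $m\geq2$ and that $m+d+1$ is divisible by $4$.
By~\cite[Theorem~A]{BERW}, there is $\phi\in\pi_m(\Riem^+(S^d),g_\circ)$ whose complexified index difference is an integer $c\neq0$.
Choose $r\geq1$ with $2r\geq(p-1)v_p(c)$.

The space $\HP^{e+r}/\HP^{e-1}$ is the Thom space of $e$ copies of the tautological bundle over $\HP^r$.
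The group $J(\HP^r)$ is finite~\cite{Ati}.
So there are arbitrarily large $e$ for which the bottom cell $S^{4e}$ is a retract.
Let $N_0$ and $\ell$ be as in Theorem~\ref{thm:bounded}, and fix such an $e$ with $N:=4e-m\geq N_0+2$.
Put $K_0=2(e+r)$, and take $K$ from Lemma~\ref{lem:segal}.
Construct $X$ as in Section~\ref{sec:deloop}, with $L\geq4K$.
As $N-d-1$ is even, we have $x_X\in\widetilde\KU{}^0(X)$.

Consider the composition
\[
\HP^{e+r}\to S^{4e}\xrightarrow{\sigma(\phi)}X\to X_{(p)} .
\]
We claim that it extends over $\HP^K$.
The attaching map $S^{4j-1}\to\HP^{j-1}$ is spin null-bordant, since it extends over a disc bundle.
So the obstruction lies in the kernel of
\[
\pi_{4j-1}(X)\otimes\Z_{(p)}\to\Omega^{\mathrm{spin}}_{4j-1}(X)\otimes\Z_{(p)} .
\]
By Lemmas~\ref{lem:deloop} and~\ref{lem:classes}(ii), this kernel embeds in $\ker(\St)\otimes\Z_{(p)}$ in degree $k=4j-1-N$.
We have $k\geq m$ and $k+d\equiv2\bmod4$, so the obstruction vanishes.

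Let $u\in\widetilde\KU{}^0(\HP^K)$ be the tautological bundle minus $2$.
By Lemma~\ref{lem:classes}(i), the localization of $x_X$ pulls back to
\[
\pm c\,(u^e+a_1u^{e+1}+\dots+a_ru^{e+r})\mod u^{e+r+1},\qquad a_i\in\Z .
\]
Compose with the map from the $(2K+2)$-skeleton of $\mathrm B\Z/p$ to $\HP^K$ induced by $\Z/p\subset S^3$.
The reduced homology of this skeleton is $p$-torsion.
The homotopy groups of the fibre of $X\to X_{(p)}$ are torsion prime to $p$.
So the composition lifts to $X$, and we restrict the lift to $\Lens_K$.
Let $x\in\KU^0(\Lens_K)$ be the pullback of $x_X$.

We have $\KU^0(\Lens_{K_0})=\Z[\eta]/(\eta^p-1,(\eta-1)^{K_0+1})$.
Send $\eta$ to a primitive $p$-th root of unity $\zeta$, and work in $\Z[\zeta]/(\zeta-1)^{K_0+1}$.
Then $u$ maps to $\zeta+\zeta^{-1}-2$, which has $(\zeta-1)$-adic valuation $2$.
So $x$ maps to an element of valuation $2e+(p-1)v_p(c)\leq K_0$.
In particular, $x$ restricts non-trivially to $\Lens_{K_0}$.

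On the other hand, $x$ is the index of a controlled family over $\Lens_K\times[0,1]$.
By Theorem~\ref{thm:bounded}, it factors through a map $\Sigma^\infty\Lens_{K+}\to\Sigma^{N-N_0-1}Y$, where $Y$ has length at most $\ell$.
Since $N-N_0-1\geq1$, Lemma~\ref{lem:segal} says that $x$ restricts to zero on $\Lens_{K_0}$.
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inddiff}]
By a theorem of Ebert and Wiemeler~\cite[Theorem~A]{EW}, we have $\Riem^+(M)\simeq\Riem^+(S^d)$.
Choose $g_0$ in the component which corresponds to that of $g_\circ$.
By Theorem~\ref{thm:main}, the group $\pi_k(\Riem^+(M),g_0)\otimes\Z_{(p)}$ is non-zero for infinitely many $k$ with $k+d+1\equiv3\bmod4$.
In these degrees, $\KO_{k+d+1}=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conc}]
The $k$-th homotopy group of the concordance space consists of the relative concordance classes of psc metrics on $D^k\times S^d$ which are standard near the boundary~\cite[Remark~2.3]{FH}.
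By Stolz' classification theorem~\cite[Section~5]{RS}, two such metrics are concordant if their difference class in $\Stolz{k+d+1}$ vanishes.
So the kernel of $\St$ maps to zero, and the claim follows from Theorem~\ref{thm:main}.
\end{proof}

\end{document}
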